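# Non-simplicity of Hamiltonian homeomorphism groups via Riemann–Roch

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cristofaro-Gardiner, Humilière, Mak, Seyfaddini and Smith proved that the group of Hamiltonian homeomorphisms of a compact surface is never simple. We give a short proof, for every genus and with or without boundary, that uses no Floer homology, pseudoholomorphic curves or gauge theory. Hamiltonian flows act on the closed one-forms with values in a prequantum line bundle, and they preserve an indefinite Hermitian form. By Riemann–Roch this form has finite positive index. The argument of a finite determinant then replaces the spectral invariants of earlier proofs.

## 1. Introduction

Let $\Sigma$ be a compact connected surface, possibly with boundary, with an area form $\omega$. Let $\mathrm{Ham}(\Sigma)$ be the group of time-one maps of Hamiltonians supported in the interior. Let $\mathrm{Homeo}_0(\Sigma,\omega)$ be the identity component of the group of area-preserving homeomorphisms that are the identity near $\partial\Sigma$. Write $\overline{\mathrm{Ham}}(\Sigma)$ for the $C^0$-closure of $\mathrm{Ham}(\Sigma)$ in this group.

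Fathi [Fa] asked whether $\overline{\mathrm{Ham}}(\Sigma)$ is simple. The main result of [CHMSS1], Theorem 1.3 there, answers this question.

**Theorem 1.** *For every such $\Sigma$, the group $\overline{\mathrm{Ham}}(\Sigma)$ is not simple. In fact it is not perfect.*

### Earlier proofs

- Cristofaro-Gardiner, Humilière and Seyfaddini treated the disc and the sphere using periodic Floer homology [CHS1, CHS2]. Polterovich and Shelukhin gave another genus-zero proof using orbifold Lagrangian Floer theory [PS].
- The general case was proved in [CHMSS1] using Lagrangian Floer theory in symmetric products. Mak, Seyfaddini and Smith give a route through orbifold Floer spectral invariants [MSS].
- The proof with the least machinery known to me is Edtmair's [Ed]. It avoids Floer homology. It uses pseudoholomorphic curves in four-manifolds, neck stretching and, in positive genus, Taubes's theorem "Seiberg–Witten = Gromov".

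Jia and Webb [JW] construct $C^0$-continuous quasimorphisms on $\mathrm{Ham}(S^2)$ by geometric group theory. Theirs vanish on the stabiliser of every equator, so they do not detect the small discs needed below.

### What is new

Theorem 1 is known. The new contribution is an elementary construction proving Theorem 2 below, from which Theorem 1 follows in half a page.

For a closed surface $S$ and a Hamiltonian $H\in C^\infty([0,1]\times S)$ with flow $\phi_H^t$, put
$$I(H)=\int_0^1\!\!\int_S H_t\,\omega\,dt .$$

**Theorem 2.** *Let $S$ be a closed connected surface of area $1$, and let $k\ge2$ be an integer. There is a homogeneous quasimorphism $\nu_k:\mathrm{Ham}(S)\to\mathbb R$ of defect at most $2/k$ such that $\mu_k(H)=\nu_k(\phi_H^1)+I(H)$ has the following properties.*

*(a) If $H$ is supported in a disc of area at most $1/(2k)$, then $\mu_k(H)=0$.*

*(b) Every disc of area $2/k$ supports some $H$ with $\mu_k(H)>0$.*

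In [CHMSS1], quasimorphisms of this kind come from Floer theory and are constructed on the sphere. Here they come, in every genus, from Stokes' theorem, Riemann–Roch and one explicit one-form on an annulus.

Section 6 shows that the $\mu_k$ have the Calabi property. It also deduces the other two applications in the abstract of [CHMSS1], and says which refinements are not recovered.

### Sources of ideas

For flat line bundles, the Hermitian form of Section 3 is the classical intersection form on twisted cohomology [DM, Sq, Th]. Gambaudo and Ghys related that form to braid signatures, and used signatures to build quasimorphisms on area-preserving groups [GG1, GG2]. The argument of a determinant is the classical quasimorphism on the universal cover of $U(p,q)$; compare [GW].

Py [Py] used prequantization to construct quasimorphisms. Systems of circles bounding equal areas come from [PS, CHMSS1]. Deducing non-simplicity from an infinite product over shrinking discs follows Le Roux [LR].

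## 2. Conventions and quoted results

Our sign convention is $\omega(X_{H_t},\cdot)=dH_t$. A *disc* is a smoothly embedded closed disc, and "supported in a disc" means supported in its interior.

A function $c$ on a group is a *quasimorphism of defect at most $\delta$* if $|c(xy)-c(x)-c(y)|\le\delta$ for all $x,y$. It is *homogeneous* if $c(x^n)=nc(x)$ for all $n\in\mathbb Z$. The homogenization $\lim_n c(x^n)/n$ exists and is within $\delta$ of $c$, so it has defect at most $4\delta$.

We use these elementary properties of a homogeneous quasimorphism of defect at most $\delta$ (see [Ca, §2.2]):

- It is conjugation invariant, and additive on commuting elements.
- Its absolute value on a product of $m$ commutators is at most $2m\delta$.
- If it vanishes on a normal subgroup $N$, it descends to the quotient. Indeed, $(xy)^n\in x^nN$ for $y\in N$.

The proof of Theorem 1 quotes four results. The first three are textbook facts about a closed connected surface $S$ of genus $g$.

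**(R) Riemann–Roch.** Fix a complex structure on $S$. Let $E$ be a Hermitian line bundle of degree $k\geq1$ with a unitary connection. The $(1,0)$-part $\partial:\Omega^0(E)\to\Omega^{1,0}(E)$ of the connection has image of codimension $k+g-1$.

Indeed, its complex conjugate is the $\bar\partial$-operator of a holomorphic line bundle of degree $-k$. For such a bundle $h^0=0$, and so $h^1=k+g-1$.

**(M) Moser.** Any two discs of equal area in $S$ are related by an element of $\mathrm{Ham}(S)$.

**(L) Loops.** The group $\pi_1\mathrm{Ham}(S)$ is finite. It has order two for the sphere and is trivial otherwise [Po, §7.2].

**(C) The Entov–Polterovich–Py criterion** [EPP, Theorem 1.7]. Let $\Sigma$ be as in Section 1, and let $f$ be a homogeneous quasimorphism on $\mathrm{Ham}(\Sigma)$. Suppose that, for some $a>0$, $f$ vanishes on $\mathrm{Ham}(B)$ for every disc $B$ of area less than $a$. Then $f$ is $C^0$-continuous.

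Result (C) dates from 2009 and asserts nothing about the existence of quasimorphisms. It is proved by using Moser's method to fragment $C^0$-small maps. The proof in [CHMSS1] also quotes $C^0$-small fragmentation, in addition to its Floer theory.

An $f$ as in (C) **extends continuously to $\overline{\mathrm{Ham}}(\Sigma)$**, as a homogeneous quasimorphism with the same defect bound $\delta$ [EPP, Proposition 1.4]. To see this, let $\phi_i\to\phi$. For fixed $n$ we have $\phi_i^n\phi_j^{-n}\to\mathrm{id}$ as $i,j\to\infty$, so
$$\limsup_{i,j}|f(\phi_i)-f(\phi_j)|\le\delta/n .$$
Thus $f(\phi_i)$ converges for every such sequence, which gives the continuous extension. Homogeneity and the defect bound pass to the limit.

## 3. A Hermitian form of finite positive index

In Sections 3 and 4, the surface $S$ is closed and connected, of genus $g$ and area $1$. Fix $k\ge2$ and put
$$p=k+g-1 .$$

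Choose a Hermitian line bundle $E\to S$ of degree $k$ and a unitary connection $\nabla$ with curvature
$$d_\nabla\nabla=-2\pi i k\,\omega .$$
The holonomy around the boundary of a disc $D$ is then $\exp(2\pi ik\,\mathrm{area}(D))$.

On smooth $E$-valued one-forms define the Hermitian form
$$Q(\alpha,\beta)=i\int_S\alpha\wedge\bar\beta,\qquad Q(\alpha)=Q(\alpha,\alpha),$$
where the coefficients are paired by the metric of $E$. We study $Q$ on the space of closed forms
$$Z=\{\alpha\in\Omega^1(E): d_\nabla\alpha=0\}.$$

**Lemma 3.** *A subspace of $Z$ on which $Q$ is positive definite has dimension at most $p$.*

*Proof.* For a section $\sigma$ of $E$, Stokes' theorem gives
$$Q(\nabla\sigma,\beta)=-i\int_S\sigma\,\overline{d_\nabla\beta}.$$
Hence
$$Q(\nabla\sigma,\alpha)=0\quad(\alpha\in Z),\qquad Q(\nabla\sigma)=2\pi k\int_S|\sigma|^2\omega\ge0. \tag{1}$$

Fix a complex structure inducing the orientation of $\omega$. Since $i\,d\bar z\wedge dz=-2\,dx\wedge dy$, we have $Q\le0$ on forms of type $(0,1)$.

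By (R), the subspace
$$Z_0=\{\alpha\in Z:\alpha^{1,0}\in\operatorname{im}\partial\}$$
has codimension at most $p$ in $Z$. Let $\alpha\in Z_0$, say $\alpha^{1,0}=\partial\sigma$. Then $\alpha-\nabla\sigma$ has type $(0,1)$, so (1) gives
$$Q(\alpha)\le Q(\alpha)+Q(\nabla\sigma)=Q(\alpha-\nabla\sigma)\le0 .$$
A positive definite subspace therefore meets $Z_0$ only in $0$. ∎

**Lemma 4.** *Let $\gamma\subset S$ be a smoothly embedded circle along which $\nabla$ has trivial holonomy. Every neighbourhood of $\gamma$ supports some $\alpha\in Z$ with $Q(\alpha)>0$.*

*Proof.* Choose coordinates $(r,\theta)\in(-\varepsilon,\varepsilon)\times\mathbb R/\mathbb Z$ on a thin annulus, with $\gamma=\{r=0\}$ and $2\pi k\,\omega=dr\wedge d\theta$. On this annulus the connection $\nabla+ir\,d\theta$ is flat and has trivial holonomy. So there is a unitary trivialization in which $\nabla=d-ir\,d\theta$.

Let $b(r)\ge0$ be a smooth bump function with compact support in $(-\varepsilon,\varepsilon)$, equal to $1$ near $0$, with $rb'(r)\le0$. Put
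$$\alpha=b(r)\,d\theta+i\,\frac{b'(r)}{r}\,dr .$$
This form is smooth because $b'$ vanishes near $0$. We compute
$$d_\nabla\alpha=b'\,dr\wedge d\theta+b'\,d\theta\wedge dr=0,
\qquad
i\,\alpha\wedge\bar\alpha=-\frac{2bb'}{r}\,dr\wedge d\theta .$$
The last form is nonnegative and not identically zero. ∎

### A maximal positive subspace

We now arrange exactly $p$ disjoint circles with trivial holonomy.

First choose $g$ disjoint circles with connected complement. They are independent in $H_1(S;\mathbb R)$. So we can make their holonomies trivial by adding a closed imaginary one-form to $\nabla$, which does not change the curvature.

Their complement is connected and has area $1$. Choose in it $k-1$ disjoint discs $D_1,\dots,D_{k-1}$, each of area $1/k$. The boundaries of these discs also have trivial holonomy.

Call the resulting circles $\gamma_1,\dots,\gamma_p$, with $\gamma_1=\partial D_1$. Choose disjoint closed annular neighbourhoods $N_j$ of the $\gamma_j$, each of area less than $1/(2k)$. Lemma 4 gives $\alpha_j\in Z$ supported in $N_j$ with $Q(\alpha_j)=1$. These forms are orthogonal because their supports are disjoint. Put
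$$V=\operatorname{span}(\alpha_1,\dots,\alpha_p),\qquad Pz=\sum_j Q(z,\alpha_j)\,\alpha_j .$$
Thus $P:Z\to V$ is the $Q$-orthogonal projection.

We have $Q\le0$ on $\ker P$. Otherwise we could enlarge $V$ to a positive definite subspace of dimension $p+1$, contradicting Lemma 3.

For $s\in[0,1]$ put $P_s=P+s(1-P)$, so that $P_0=P$ and $P_1=1$. For every $z\in Z$,
$$Q(P_sz)=Q(Pz)+s^2Q(z-Pz)\ \ge\ Q(z). \tag{2}$$

## 4. The quasimorphisms

The Hamiltonians on $S$ form a group $\mathcal G$ under
$$(H\#K)_t=H_t+K_t\circ(\phi_H^t)^{-1},$$
and $\phi^t_{H\#K}=\phi_H^t\phi_K^t$. The maps $H\mapsto\phi_H^1$ and $I$ are homomorphisms on $\mathcal G$.

### The action on $Z$

We recall the standard prequantum lift $\hat\phi_H^t:E\to E$ of $\phi_H^t$. On the fibre $E_x$ it is parallel transport along $\tau\mapsto\phi_H^\tau(x)$, $0\le\tau\le t$, multiplied by
$$\exp\Big(2\pi ik\int_0^tH_\tau(\phi_H^\tau(x))\,d\tau\Big).$$

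The lift is unitary and preserves $\nabla$. It suffices to check the latter locally and for short times. Write $\nabla=d-2\pi ik\lambda$ with $d\lambda=\omega$. The lift multiplies by $e^{2\pi ikA_t}$, where
$$A_t=\int_0^t\big(\lambda(X_{H_\tau})+H_\tau\big)\circ\phi_H^\tau\,d\tau .$$
Cartan's formula gives $dA_t=(\phi_H^t)^*\lambda-\lambda$, which is the required condition.

Since $\hat\phi_H^t$ preserves $\nabla$, it carries the lifted vector field of $K_t$ to that of $K_t\circ(\phi_H^t)^{-1}$. Hence $\hat\phi^t_{H\#K}=\hat\phi^t_H\hat\phi^t_K$.

Let $T_H^t$ be the push-forward of $E$-valued one-forms by $\hat\phi_H^t$. It preserves $Z$ and $Q$, and
$$T^t_{H\#K}=T_H^tT_K^t .$$

### The definition

For $H,K\in\mathcal G$, $s,t\in[0,1]$ and $0\ne v\in V$, two applications of (2) give
$$Q(PT_H^tP_sT_K^tv)\ge Q(v)>0 .$$
Therefore
$$\det\big(PT_H^tP_sT_K^t|_V\big)\ne0. \tag{3}$$

In particular,
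$$\Delta_H(t)=\det\big(PT_H^t|_V\big)=\det\big[\,Q(T_H^t\alpha_j,\alpha_l)\,\big]_{j,l=1}^p$$
is a continuous path in $\mathbb C\setminus\{0\}$ starting at $1$. Take its continuous argument with $\arg\Delta_H(0)=0$, and define
$$c_k(H)=\frac{\arg\Delta_H(1)}{2\pi kp}.$$

**Lemma 5.** *The function $c_k$ is a quasimorphism on $\mathcal G$ of defect at most $1/(2k)$.*

*Proof.* Let $F(s,t)$ be the determinant in (3). It is continuous and nowhere zero on $[0,1]^2$, and
$$F(s,0)=1,\qquad F(0,t)=\Delta_H(t)\Delta_K(t),\qquad F(1,t)=\Delta_{H\#K}(t).$$
So $2\pi kp\,\big(c_k(H\#K)-c_k(H)-c_k(K)\big)$ is the change of argument of $F(s,1)$ as $s$ runs from $0$ to $1$.

Now $F(s,1)$ is a polynomial in $s$ of degree at most $p$, with no root in $[0,1]$. The argument of each linear factor changes by less than $\pi$ along $[0,1]$. The total change is therefore at most $p\pi$ in absolute value. ∎

Let $\mu_k$ be the homogenization of $c_k$. It has defect at most $2/k$.

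**Lemma 6.** *If $\phi_H^1=\mathrm{id}$, then $\mu_k(H)=I(H)$.*

*Proof.* By (L), infinitely many powers of $H$ in $\mathcal G$ generate contractible loops. So it suffices to prove $c_k(H)=I(H)$ when the loop $\phi_H^t$ is contractible.

In that case, choose a smooth family $H^s$ with $H^0=0$, $H^1=H$ and $\phi^1_{H^s}=\mathrm{id}$ for all $s$. Fix $x\in S$ and put $u(s,t)=\phi^t_{H^s}(x)$. By the curvature formula, $\hat\phi^1_{H^s}$ acts on $E_x$ as $e^{2\pi ik\,a(s)}$, where
$$a(s)=\int_{[0,s]\times[0,1]}u^*\omega+\int_0^1H^s_t(u(s,t))\,dt .$$
An automorphism of $(E,\nabla)$ covering the identity is a constant scalar. Since $a(s)$ is continuous in $x$, it follows that $a(s)$ is independent of $x$.

Using $\omega(\partial_su,\partial_tu)=-dH^s_t(\partial_su)$, we get
$$a'(s)=\int_0^1(\partial_sH^s_t)\big(\phi^t_{H^s}(x)\big)\,dt .$$
Integrate this over $x\in S$. The flow preserves area, so $a'(s)=\frac{d}{ds}I(H^s)$. As $a(0)=0$, we obtain $a(s)=I(H^s)$.

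The function $(s,t)\mapsto\Delta_{H^s}(t)$ is continuous and nowhere zero on the square. It equals $1$ when $s=0$ or $t=0$, and it equals $e^{2\pi ikp\,I(H^s)}$ when $t=1$. Hence $\arg\Delta_H(1)=2\pi kp\,I(H)$. ∎

### Proof of Theorem 2

By Lemma 6, $\mu_k-I$ vanishes on the kernel of $\mathcal G\to\mathrm{Ham}(S)$. It therefore descends to a homogeneous quasimorphism $\nu_k$ on $\mathrm{Ham}(S)$, of defect at most $2/k$.

Conjugation invariance of $\nu_k$ gives $\mu_k(H\circ\phi)=\mu_k(H)$ for all $\phi\in\mathrm{Ham}(S)$. By (M), we may therefore replace any disc by another of the same area.

(a) The open disc $D_1\setminus N_1$ has area greater than $1/(2k)$ and misses every $N_j$. We may assume that $H$ is supported in it. Then $T_H^t$ fixes each $\alpha_j$, and the same holds for all powers of $H$. So $\mu_k(H)=0$.

(b) The disc $D_1\cup N_1$ lies in the interior of a disc $D'$ that has area less than $2/k$ and misses $N_2,\dots,N_p$. Let $H$ be time-independent, supported in $D'$, and equal to $1$ near $N_1$. Then
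$$T^t_H\alpha_1=e^{2\pi ikt}\alpha_1,\qquad T_H^t\alpha_j=\alpha_j\quad(j>1).$$
So $c_k$ takes the value $n/p$ on the $n$-th power of $H$, and $\mu_k(H)=1/p>0$. Every disc of area $2/k$ contains a disc with the same area as $D'$, so (b) follows. ∎

## 5. Proof of Theorem 1

Cap off the boundary of $\Sigma$, if any, to get a closed surface $S$. Extend $\omega$ to $S$ and rescale it to have total area $1$; rescaling does not change the groups. Extension by the identity embeds $\overline{\mathrm{Ham}}(\Sigma)$ in $\overline{\mathrm{Ham}}(S)$.

For $k\ge2$ put $f_k=\nu_k-\nu_2$, so that
$$f_k(\phi_H^1)=\mu_k(H)-\mu_2(H).$$
This is a homogeneous quasimorphism of defect at most $2$. By Theorem 2(a), it vanishes on $\mathrm{Ham}(B)$ for every disc $B$ of area at most $1/(2k)$. By (C) and the remark following it, $f_k$ extends continuously to $\overline{\mathrm{Ham}}(S)$ with defect at most $2$. Consequently,
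$$\psi\text{ is a product of }m\text{ commutators}\quad\Longrightarrow\quad|f_k(\psi)|\le4m\ \text{ for all }k. \tag{4}$$

We construct $\psi\in\overline{\mathrm{Ham}}(\Sigma)$ for which the sequence $f_k(\psi)$ is unbounded.

Put $k_n=4^n$. In a compact part of a Darboux chart in the interior of $\Sigma$, choose pairwise disjoint round discs $B_n$ of area $2/k_n$, for all $n\ge n_0$. This is possible for large $n_0\geq2$ because the radii are summable.

Each $B_n$ has area less than $1/4$, so $\mu_2$ vanishes on Hamiltonians supported in it. By Theorem 2(b), there is $\phi_n\in\mathrm{Ham}(B_n)$ with $f_{k_n}(\phi_n)>0$. For $l>n$, the disc $B_l$ has area at most $1/(2k_n)$. Thus
$$f_{k_n}(\phi_n)>0,\qquad f_{k_n}(\phi_l)=0\quad(l>n). \tag{5}$$

The $\phi_n$ commute, so each $f_k$ is additive on the group they generate. We can therefore choose positive integers $e_n$ inductively so that
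$$\psi_n=\phi_{n_0}^{e_{n_0}}\cdots\phi_n^{e_n}\qquad\text{satisfies}\qquad f_{k_n}(\psi_n)\ge n .$$
By (5), $f_{k_n}(\psi_l)=f_{k_n}(\psi_n)\ge n$ for all $l\ge n$.

The discs $B_n$ are disjoint and their diameters tend to $0$. So the $\psi_l$ and their inverses converge uniformly, and $\psi=\lim\psi_l$ is an area-preserving homeomorphism supported in the interior of $\Sigma$. Running the isotopies in all the $B_n$ simultaneously joins $\psi$ to the identity through such homeomorphisms. Hence $\psi\in\overline{\mathrm{Ham}}(\Sigma)$.

By continuity, $f_{k_n}(\psi)\ge n$ for every $n\geq n_0$. By (4), $\psi$ is not a product of commutators.

So the commutator subgroup of $\overline{\mathrm{Ham}}(\Sigma)$ is proper. It is normal, and it is nontrivial because $\mathrm{Ham}(\Sigma)$ is not abelian. ∎

## 6. The Calabi property and the other applications

This section is not needed for Theorem 1. It uses one more classical result, Banyaga's theorem that $\mathrm{Ham}(S)$ is perfect when $S$ is closed [Ba].

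**Corollary 7 (Calabi property).** *For every Hamiltonian $H$ on a closed connected surface $S$ of area $1$,*
$$\mu_k(H)=\int_0^1\!\!\int_SH_t\,\omega\,dt+O(1/k).$$

*Proof.* Write $\phi_H^1$ as a product of $m$ commutators. Then $|\mu_k(H)-I(H)|=|\nu_k(\phi_H^1)|\le4m/k$. ∎

When $\partial\Sigma\ne\emptyset$, the Calabi homomorphism on $\mathrm{Ham}(\Sigma)$ is $\mathrm{Cal}(\phi_H^1)=I(H)$, for $H$ supported in the interior. The next statement is due to [CHMSS1] for the Oh–Müller subgroup of hameomorphisms, and to [CHMSS2, MT] for the whole group. The device of working modulo null sequences is from [CHMSS2].

**Corollary 8.** *If $\partial\Sigma\neq\emptyset$, then $\mathrm{Cal}$ extends to a homomorphism $\overline{\mathrm{Ham}}(\Sigma)\to\mathbb R$. In particular, it extends to the group of hameomorphisms.*

*Proof.* Embed $\Sigma$ in $S$ as in Section 5. Rescaling $\omega$ only multiplies $\mathrm{Cal}$ by a constant.

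On $\mathrm{Ham}(\Sigma)$ put $q_k=\nu_k+\mathrm{Cal}$, so that $q_k(\phi_H^1)=\mu_k(H)$. By Theorem 2(a) and (C), $q_k$ extends to $\overline{\mathrm{Ham}}(\Sigma)$ with defect at most $2/k$.

Let $W$ be the vector space of real sequences modulo those tending to $0$. Since the defects tend to $0$, the map $\phi\mapsto[(q_k(\phi))_k]$ is a homomorphism $\overline{\mathrm{Ham}}(\Sigma)\to W$. By Corollary 7, it sends each $\phi\in\mathrm{Ham}(\Sigma)$ to the class of the constant sequence $\mathrm{Cal}(\phi)$.

Compose it with a linear functional on $W$ that takes the class of $(1,1,\dots)$ to $1$. Such a functional exists by the axiom of choice. ∎

**Corollary 9.** *For every closed connected $S$, the space of continuous homogeneous quasimorphisms on $\overline{\mathrm{Ham}}(S)$ is infinite-dimensional. In particular, this holds for $\overline{\mathrm{Ham}}(S^2)=\mathrm{Homeo}_0(S^2,\omega)$.*

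*Proof.* By (5), the matrix $\big(f_{k_n}(\phi_l)\big)$ is triangular with nonzero diagonal. So the $f_{k_n}$ are linearly independent. ∎

**What is not claimed.** I do not claim that the $\mu_k$ agree with the link spectral invariants of [CHMSS1], or that they are Lipschitz for Hofer's metric. Corollary 7 is thus the analogue, for the new invariants, of the Calabi property proved there. The Hofer-geometric refinements in that paper are not reproved here. These are the properness of the finite-energy subgroup, the integral formula for the extension of $\mathrm{Cal}$ to hameomorphisms, and the Hofer–Lipschitz bound for quasimorphisms on the sphere. None of them is part of Theorem 1.
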